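\documentclass[a4paper,10pt]{amsart}

\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}{Observation}
\newcommand{\eps}{\varepsilon}

\title{Locally resilient vertex-critical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $k\ge 4$ and all large $n$, some $k$-chromatic vertex-critical graph on $n$ vertices stays $k$-chromatic after the deletion of any edge set of maximum degree at most $c_kn^{(k-3)/(k-2)}$. Here $c_k>0$, and $c_k=(e+o(1))/k$ as $k\to\infty$. Both the exponent and the constant $e$ are best possible, even if only the edges of a single star may be deleted. This solves a problem of Erd\H{o}s from 1985 in a stronger form, in which deletions are limited at each vertex rather than in total.
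\end{abstract}

\maketitle

\section{Introduction}

A graph can be minimal for its chromatic number in two natural senses, depending on whether one deletes vertices or edges. A graph $G$ is \emph{$k$-chromatic vertex-critical} if $\chi(G)=k$ and $\chi(G-v)=k-1$ for all $v\in V(G)$, and a set $R\subseteq E(G)$ is \emph{critical} if $\chi(G-R)<\chi(G)$. In familiar vertex-critical graphs, such as cliques and odd cycles, each edge is critical on its own. It is an old question how badly this can fail.

Dirac conjectured in 1970 that for each $k\ge4$, some $k$-chromatic vertex-critical graph has no critical edge. After constructions by Brown~\cite{brown} and Lattanzio~\cite{lattanzio} for special values of $k$, Jensen~\cite{jensen} confirmed this for all $k\ge5$. In 1985, Erd\H{o}s~\cite{erdos} asked whether one can also exclude all critical sets of at most $r$ edges, and how fast $r$ can grow with the order of the graph. Let $f_k(n)$ be the largest $r$ such that some $k$-chromatic vertex-critical graph on $n$ vertices has no critical set of at most $r$ edges.

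Martinsson and Steiner~\cite{ms} used perfect matchings in random hypergraphs to give a positive answer when $k$ is large in terms of $r$. Skottova and Steiner~\cite{ss} then showed for every $k\ge5$ that $f_k(n)=\Omega(n^{1/3})$, with the better bound $\Omega(n^{1/2})$ for infinitely many $n$. They also proved $f_k(n)=O(n/(\log n)^c)$ for all $k\ge 4$ and an absolute constant $c>0$. The case $k=4$ is recorded as open, even for $r=1$, in~\cite{ss} and in recent work of Ferudun~\cite{ferudun}.

One can ask for much more by allowing $r$ deletions \emph{at every vertex}. This is local resilience in the sense of Sudakov and Vu~\cite{sv}; see Kang and McDiarmid~\cite{km} for the corresponding question on the chromatic number of random graphs. Qualitatively, no stronger robustness is possible. Indeed, every vertex-critical graph with an edge has a critical star, so if it withstands the deletion of every member of a subgraph-closed class, then that class has bounded maximum degree.

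\medskip
\paragraph{\textbf{Our contribution.}} We show that locally resilient vertex-critical graphs exist for all $k\ge4$ and all $r$, and we determine how large $r$ can be. Write $\Delta(R)$ for the largest number of edges of $R$ at one vertex.

\begin{theorem}\label{thm:main}
For every $k\ge4$ there is $c_k>0$ such that for every sufficiently large $n$, there is a $k$-chromatic vertex-critical graph $G$ on $n$ vertices with $\chi(G-R)=k$ for all $R\subseteq E(G)$ satisfying
$$\Delta(R)\le c_k\,n^{\frac{k-3}{k-2}}.$$
As $k\to\infty$, one can take $c_k=\big(e-O(\frac{\log k}{\sqrt k})\big)\frac1k$.
\end{theorem}

\begin{theorem}\label{thm:upper}
For $k\ge4$, every $k$-chromatic vertex-critical graph on $n$ vertices has a critical star with at most $C_k\,n^{\frac{k-3}{k-2}}$ edges, where
$$C_k=\left(\frac{3(k-1)}{(k-2)!}\right)^{\frac1{k-2}}=\left(e+O\left(\frac{\log k}{k}\right)\right)\frac1k.$$
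\end{theorem}

In particular, once $n$ is large in terms of $k$,
$$f_k(n)=\left(1+O\left(\frac{\log k}{\sqrt k}\right)\right)\frac ek\,n^{\frac{k-3}{k-2}},$$
and the same formula holds for the local version of $f_k$. We do not determine the exact leading constant for any fixed $k$. Whether $f_k(n)/n^{(k-3)/(k-2)}$ converges remains open.

The idea of the construction is as follows. As in Zykov's graphs~\cite{zykov}, we use ``test'' vertices, and force every $(k-1)$-coloring to show all colors on the neighborhood of some test. Each of these colors appears on more than $r$ neighbors, and each test can be made the only one that fails. The difficulty is that \emph{every} vertex has to be a test, including those that do the forcing. We achieve this with a forcing mechanism that is bipartite outside a bounded core, which is built from the Borsuk graph of Erd\H{o}s and Hajnal~\cite{eh}. The constant $e$ arises because $n/r$ sets of size about $r$ can serve roughly $\binom{n/r}{k-2}$ tests.

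\medskip
\paragraph{\textbf{Notation.}} Throughout, $q:=k-1\ge3$, and all colorings use the colors $0,\dots,q-1$. A set of $q$ vertices is \emph{rainbow} if its colors are distinct. To \emph{join} two vertex sets is to add all edges between them. We write $[a]=\{1,\dots,a\}$.

\section{Proof of Theorem~\ref{thm:main}}

We begin with some gadgets. A \emph{palette} is an independent set of $q$ vertices, listed as $P=(y_0,\dots,y_{q-1})$. We call $j$ the \emph{index} of $y_j$, and say that $P$ is \emph{on} in a coloring if every $y_j$ has color $j$. A \emph{copy} of $P$ is a new palette $P'=(y'_0,\dots,y'_{q-1})$ with edges $y_iy'_j$ for all $i\ne j$. If $P$ is rainbow in a proper coloring, then each $y'_j$ has the color of $y_j$.

Each of the following gadgets is attached to an \emph{input} palette $P$, which we do not count as part of the gadget.
\begin{itemize}
\item A \emph{fork} consists of a copy $P'$ of $P$, a vertex $w$ adjacent to all $y_j$ with $j\notin\{0,2\}$, and two \emph{outputs} $P^0,P^2$. Here $P^i$ is a copy of the palette obtained from $P'$ by replacing $y_i'$ with $w$.
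\item A \emph{selector of length $\ell$} is a binary tree of $\ell-1$ forks, each attached to an output of its parent, with the root attached to $P$. The $\ell$ unused outputs are the outputs of the selector, and we require their depths to differ by at most one. For $\ell=1$ the only output is $P$.
\item A \emph{register of color $j$, length $\ell$ and side $\eps\in\{0,1\}$} is a selector of length $\ell$ in which every output is followed by $1+\eps$ successive copies and then by a vertex called a \emph{pin}. The pin has index $j$ and is adjacent to the vertices of the last copy whose index is not $j$.
\end{itemize}
These gadgets are bipartite. We name the \emph{sides} $0$ and $1$ so that inputs and outputs have side $0$; the pins then have side $\eps$. The \emph{default color} of a vertex is its side.

The \emph{height} of a vertex in a fork is the largest number of forks on a descending path that starts with this fork. All other vertices have height $0$. A selector of length $\ell$ has at most $2^{1-h}\ell$ forks of height $h$. Every vertex also has one of $7q+1$ \emph{positions}: there are $3q+1$ in a fork, $2q$ in the copies leading to a pin, and $2q$ for pins, according to index and side. The position determines the side and the index, if there is one.

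\begin{observation}\label{obs:route}
Consider a selector (or a register of color $j$).
\begin{enumerate}[label=(\alph*)]
\item In every proper coloring with the input on, some output is on (some pin has color $j$).
\item Given any output (any pin), there is a proper coloring with the input on in which this output is on (this pin has color $j$). All other outputs avoid color $1$, and all other pins and the copies leading to them have default colors. Every vertex is colored with $0$, $1$, $2$ or its index, and no two vertices with non-default colors agree in both position and height.
\end{enumerate}
\end{observation}
\begin{proof}
If the input of a fork is on, then $P'$ is on, $w$ has a color $i\in\{0,2\}$, and $P^i$ is on. This gives (a). For (b), follow the path to the given output. If it leaves a fork through $P^i$, turn $P'$ and $P^i$ on, color $w$ with $i$, and color all of $P^{2-i}$ with $2-i$. In a register, also turn on the copies leading to the given pin and color the pin with $j$. Use default colors everywhere else.
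\end{proof}

The next lemma provides the core. It is essential that $a$ does not depend on $\mathcal K$.

\begin{lemma}\label{lem:core}
There is $a=a(q)$ such that for every finite non-empty set $\mathcal K$ and every map $\iota:\mathcal K\to[a]$, there are a finite graph $\Gamma$, a partition of $V(\Gamma)$ into non-empty sets $Y_1,\dots,Y_a$ with \emph{sides} $\eps_1,\dots,\eps_a\in\{0,1\}$, disjoint palettes $P_\kappa$ contained in parts of side $0$, and proper colorings $\psi_\kappa$ of $\Gamma$ $(\kappa\in\mathcal K)$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item In every proper coloring of $\Gamma$, some $P_\kappa$ is rainbow.
\item Under $\psi_\kappa$, the palette $P_\kappa$ is on, and all $P_\lambda$ with $\lambda\neq\kappa$ are colored entirely with $0$.
\item For $i=\iota(\kappa)$, the set $Y_i$ is disjoint from $P_\kappa$, and $\psi_\kappa$ colors $Y_i$ with $\eps_i$ and all its neighbors with $1-\eps_i$.
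\end{enumerate}
\end{lemma}
\begin{proof}
We work on the unit sphere in $\mathbb R^q$, and write $B(x,\rho)$ for its points at Euclidean distance less than $\rho$ from $x$. Partition the sphere into $a$ regions, the $i$-th contained in some $B(x_i,\frac1{10})$. Four of the regions are to be the \emph{caps} $B(x_i,\frac1{20})$ with $x_i\in\{\pm\mathbf e_1,\pm\mathbf e_2\}$. The caps around $-\mathbf e_1,-\mathbf e_2$ get side $1$, and all other regions get side $0$.

For $\kappa\in\mathcal K$ and $i=\iota(\kappa)$, choose $\mathbf e\in\{\mathbf e_1,\mathbf e_2\}$ with $|\langle x_i,\mathbf e\rangle|\le1/\sqrt2$ and a point $z_\kappa$ in the cap around $\mathbf e$. Take these points distinct. The projection of $x_i$ to $z_\kappa^\perp$ has length more than $0.6$. Choose unit vectors $v_0,\dots,v_{q-1}$ forming a regular simplex in $z_\kappa^\perp$ such that $v_{\eps_i}-v_{1-\eps_i}$ is a positive multiple of this projection. As $|v_0-v_1|\ge\sqrt2$,
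$$\langle x_i,v_{\eps_i}\rangle>0.4,\qquad\langle x_i,v_{1-\eps_i}\rangle<-0.4,\qquad|\langle x_i,v_j\rangle|<0.1\quad(j\ge2).$$
Since $\dim z_\kappa^\perp\ge2$, a small generic rotation of the simplex preserves these inequalities and makes the numbers $\langle z_\lambda,v_j\rangle$, $0\le j<q$, distinct for each $\lambda\ne\kappa$. Let $\gamma_\kappa(x)$ be the least $j$ that maximizes $\langle x,v_j\rangle$. Then
\begin{equation}\label{eq:wide}
\gamma_\kappa=\eps_i\ \text{ on }B(x_i,0.15),\qquad\gamma_\kappa=1-\eps_i\ \text{ on }B(-x_i,0.15).
\end{equation}
Choose $\rho>0$ so that each $B(z_\lambda,2\rho)$ lies in its cap, and $\gamma_\kappa$ is constant on $B(-z_\lambda,2\rho)$ whenever $\lambda\ne\kappa$. By compactness there is $0<\delta<\min\{\rho/2,1/20\}$ such that, for every $\kappa$ and its simplex, $\max_j\langle x,v_j\rangle\ge\delta$ outside $B(z_\kappa,\rho/2)\cup B(-z_\kappa,\rho/2)$.

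Make two points $x,x'$ adjacent if $|x+x'|<\delta$. If $q$ closed sets cover the sphere, then one contains two antipodal points, by the Borsuk--Ulam theorem (see~\cite{matousek}). Hence this graph is not $q$-colorable, and by the de Bruijn--Erd\H{o}s theorem~\cite{dbe} neither is some finite subgraph $K$. Let $U_\kappa:=V(K)\cap B(z_\kappa,\rho)$, and let $X_\kappa\subseteq B(-z_\kappa,2\rho)$ be its neighborhood in $K$. The union of the $U_\kappa$ is independent. Delete it from $K$ to obtain $\Gamma_0$.

Each $\gamma_\kappa$ is proper on $\Gamma_0$. Indeed, both ends of an edge $xx'$ have distance at least $\rho$ from $z_\kappa$, and thus at least $\rho/2$ from $-z_\kappa$. If both had color $j$, we would get $\langle x+x',v_j\rangle\ge2\delta$.

To obtain $\Gamma$, add for each $\kappa$ a palette $Q_\kappa$ whose vertex of index $j$ is adjacent to all $x\in X_\kappa$ with $\gamma_\kappa(x)\ne j$. Then add a copy $Q'_\kappa$ of $Q_\kappa$ and a copy $P_\kappa$ of $Q'_\kappa$. Assign $Q_\kappa$ and $P_\kappa$ to the region of $z_\kappa$, and $Q'_\kappa$ to that of $-z_\kappa$. Let $Y_i$ consist of the vertices in the $i$-th region. If there are none, add an isolated vertex, which all $\psi_\kappa$ will color with $\eps_i$.

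In a proper coloring of $\Gamma$, some $X_\kappa$ carries all colors, since otherwise the coloring of $\Gamma_0$ would extend to $K$. Each vertex of $X_\kappa$ is adjacent to at least one of any two vertices of $Q_\kappa$. So $Q_\kappa$ is rainbow, and (i) follows.

Let $\psi_\kappa$ agree with $\gamma_\kappa$ on $\Gamma_0$, and turn $Q_\kappa,Q'_\kappa,P_\kappa$ on. For $\lambda\ne\kappa$ the set $X_\lambda$ is monochromatic. Color $Q_\lambda$ with $2$ if color $0$ appears on $X_\lambda$, and with $0$ otherwise. Color $Q'_\lambda$ with $1$ and $P_\lambda$ with $0$. This coloring is proper and satisfies (ii).

If region $i=\iota(\kappa)$ is not a cap, then no palette meets $Y_i$ or its neighborhood, and (iii) follows from~\eqref{eq:wide}. If it is a cap, say around $\pm\mathbf e_1$, then $z_\kappa$ lies in the cap around $\mathbf e_2$. For each $z_\lambda$ in the cap around $\mathbf e_1$, the set $X_\lambda$ has color $1$ by~\eqref{eq:wide}. Thus $Q_\lambda,Q'_\lambda,P_\lambda$ have colors $0,1,0$, and together with~\eqref{eq:wide} this gives (iii).
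\end{proof}

\paragraph{\textbf{Parameters.}} Fix $q$ and a constant $c_k>0$, and put
$$r:=\lfloor c_kn^{1-1/(q-1)}\rfloor,\qquad m:=n/r=\Theta(n^{1/(q-1)}).$$
Until the final proof of this section, $n$ is large and implicit constants may depend on $q$ and $c_k$. Let either $t:=0$, or $q\ge25$ and $t:=\lfloor\sqrt q\rfloor-2$. The first choice works for all $q$, and the second gives the constant $e$. For $t=0$ there are no blocks or pools, and everything that refers to them can be ignored.

Choose $t$ disjoint \emph{blocks} of $t+2$ colors each from $\{4,\dots,q-1\}$. Each block has two \emph{base colors} $b,b'$ and $t$ \emph{signal colors}. To each block belong $q^4$ vertex sets called \emph{pools}, listed in a fixed order. A pool is an $\ell_0\times\ell_0$ array of \emph{cells} with $s$ vertices each, where
$$s:=\lceil(1+1/q)r\rceil,\qquad\ell_0:=\left\lfloor\sqrt{\frac{(1-1/q)n}{tq^4s}}\right\rfloor.$$
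Put $p:=q-1-t(t-2)$ and $\Phi:=\big(\binom{q^4}t\ell_0^{2t}\big)^{t-2}$, with $\Phi:=1$ if $t=0$. Since $t(t-2)\le q-4$ for $t>0$ and $r=\Theta(m^{q-2})$, we have $\Phi\le r$. We will choose $c_k$ so that
\begin{equation}\label{eq:condition}
\Phi\cdot(m/q^{30})^p\ge n,
\end{equation}
and we assume this from now on.

\medskip
\paragraph{\textbf{Groups.}} The vertex set of $G$ will be partitioned into \emph{groups}, each of which has a \emph{kind} and a side. The \emph{source kinds} are the symbols $Y_1,\dots,Y_a$ and, for each pool $W$, two symbols $W$ and $D_W$. Each source kind $\sigma$ starts a \emph{chain} of three kinds $\sigma,\sigma^+,\sigma^{++}$, and there are four more kinds $*_0,\dots,*_3$. We complete the successor map $\kappa\mapsto\kappa^+$ by $\sigma^{+++}:=*_0$ and $*_i^+:=*_{i+1\bmod4}$. The pool $W$ is the \emph{home} of the kinds $W$, $W^+$ and $D_W$. Other kinds have no home.

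Apply Lemma~\ref{lem:core} to the set $\mathcal K$ of kinds, with any map $\iota$ that sends the chain of $Y_i$ to $i$ for each $i$. A \emph{role} is one of the words ``group'' and ``pattern'', or a color, or an ordered pair of distinct colors. The number of pairs of a role and a position is $(q^2+2)(7q+1)\le q^5$. The groups are as follows.
\begin{itemize}
\item Kind $Y_i$ has a group of size $2qr$ and side $\eps_i$ for each vertex of $Y_i$.
\item Kind $W$ has one group, the pool $W$, of side $0$.
\item Kind $D_W$ has a group of size $\lceil nm^{-1/3}\rceil$, side $1$ and index $j$ for each color $j$.
\item Every other kind has a group of size $\lceil\nu2^{-h}\rceil+r$ for each role, position and integer height $0\le h\le\log_2n$. Its side and index are those of the position. Here $\nu:=nm^{-1/q}$ for the kinds $Y_i^+$, $\nu:=nm^{-1/q^2}$ for the kinds $Y_i^{++}$, and $\nu:=nq^{-13}$ otherwise.
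\end{itemize}
There are $6tq^4+4\le q^6$ kinds outside the chains of the $Y_i$. So the total size is at most $(1-1/q+2/q^2+o(1))n<n$. We enlarge one group of kind $*_0$ and height $0$ to make it exactly $n$.

If $t=0$, or if a group $Z$ has kind $Y_i$ or $Y_i^+$, then no block is \emph{available} for $Z$. Otherwise we declare exactly $t-2$ blocks available for $Z$, subject to two restrictions:
\begin{enumerate}[label=(A\arabic*)]
\item no available block contains the index of $Z$;
\item if the kind of $Z$ is in the chain of $W$ or of $D_W$, then the block of $W$ is not available.
\end{enumerate}
The signal colors of the available blocks are the \emph{shared colors} of $Z$, and all other colors are \emph{private}. One private color is the \emph{anchor} of $Z$. It is $3$ if $Z$ is a pool, and $1-\eps$ if $Z$ is any other group of side $\eps$.

A \emph{pattern} for $Z$ consists of $t$ pools from each available block. We match these pools, in order, with the signal colors of their block. An \emph{address} for $Z$ is a pattern together with one cell from each of its pools, so it has one cell for each shared color. Let $\Phi(Z)$ be the number of addresses, and let $p(Z)$ be the number of private colors other than the anchor. Then $(\Phi(Z),p(Z))$ equals $(1,q-1)$ for the kinds $Y_i,Y_i^+$, and $(\Phi,p)$ for all other kinds. Put
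$$\ell(Z):=\big\lceil(|Z|/\Phi(Z))^{1/p(Z)}\big\rceil.$$

\paragraph{\textbf{Networks.}} We extend $\Gamma$ to a graph $H$ by attaching the following \emph{network} for each kind $\kappa$.
\begin{itemize}
\item To $P_\kappa$, attach a selector with role ``group'' that has one output for each group of kind $\kappa$.
\item To the output of a group $Z$, attach for each private color $j$ a register of color $j$, with role $j$ and side opposite to that of $Z$. Its length is $1$ if $j$ is the anchor, and $\ell(Z)$ otherwise. The pins of these registers are the \emph{private pins of $Z$}.
\item If $Z$ has shared colors, also attach to its output a selector with role ``pattern'' that has one output for each pattern for $Z$.
\item To the output of a pattern, attach for each of its pools $W$, matched with $j$ say, and each color $i\ne j$ a register of color $i$, with role $(j,i)$ and side $1$. Its length is $\ell_0$ if $i$ is a base color of the block of $W$, and $1$ otherwise. Its pins are \emph{drivers of $W$}.
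\end{itemize}

Every vertex of $H$ will be represented by a \emph{class} of $2qr$ vertices inside a group. A vertex of $\Gamma$ is represented by its own group. A driver of $W$ with index $i$ is placed in the group of kind $D_W$ with index $i$. Every other vertex of the network of $\kappa$ is placed in the group of kind $\kappa^+$ given by its role, position and height. Some vertices of a group may belong to no class.

\begin{lemma}\label{lem:fit}
The classes can be chosen pairwise disjoint.
\end{lemma}
\begin{proof}
There are $O(\log n)$ groups, each with $O(1)$ patterns. Hence there are $O(\sqrt m\log n)$ drivers, and their classes need only $o(nm^{-1/3})$ vertices.

Let $T(\kappa)$ be the total length of the selectors in the network of $\kappa$, including those in registers. This network needs at most $4qr2^{-h}T(\kappa)$ vertices in any one group of kind $\kappa^+$ and height $h$. From the definition of $\ell(Z)$,
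$$T(Y_i)=O\big(m^{1-\frac1{q-1}}\big),\qquad T(Y_i^+)=O\big(m^{1-\frac1{q(q-1)}}\log n\big).$$
So the groups of kinds $Y_i^+$ and $Y_i^{++}$ are large enough. For all kinds $\kappa$ other than the $Y_i$ and $Y_i^+$, condition~\eqref{eq:condition} gives
$$T(\kappa)\le q^{-29}m\sum_{Z\text{ of kind }\kappa}(|Z|/n)^{1/p}+o(m).$$
The sum is $o(1)$ for $\kappa=Y_i^{++}$. For each of the at most $q^6$ remaining kinds it is at most $q^5\sum_{h\ge0}2^{-h/p}+o(1)\le2q^6+o(1)$. Together these networks therefore have total length at most $q^{-16}m$. In a group of height $h$ they need at most $4q^{-15}n2^{-h}\le nq^{-13}2^{-h}$ vertices. These bounds also show that all heights are at most $\log_2n$.
\end{proof}

\paragraph{\textbf{The graph.}} List the vertices of each group $Z$ so that each class and each cell is consecutive, and assign the addresses for $Z$ to them cyclically. As $|Z|\ge r\ge\Phi$, every address is used at least once, and it is used at most $\ell(Z)^{p(Z)}$ times.

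Consider the Cartesian product, over the private colors of $Z$, of the sets of private pins of that color. It has $\ell(Z)^{p(Z)}$ points. A \emph{box} is a non-empty product of subsets of the factors. By repeatedly splitting a box in two, we can partition the product into any number of boxes between $1$ and $\ell(Z)^{p(Z)}$. We may thus give every $v\in Z$ a box so that, for each address, the boxes of the vertices with this address partition the product.

Let $G'$ have the following edges.
\begin{enumerate}[label=(E\arabic*)]
\item The classes of adjacent vertices of $H$ are joined.
\item The class of a driver of $W$ is joined to all of $W$, unless its index is one of the base colors $b,b'$ of $W$. The $i$-th driver of a register of color $b$ is joined to the $i$-th row of $W$, and the $i$-th driver of a register of color $b'$ to the $i$-th column.
\item Every vertex is joined to the cells of its address.
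\item Every vertex is joined to the classes of all pins that occur in its box.
\end{enumerate}
Each group is independent in $G'$. For a vertex $v$, let $\tau(v)$ be the set of pools in its pattern. Let $\omega(v)$ be the set of pools $W$ such that the group of $v$ has kind $W^+$ or $D_W$, or $v$ lies in a class from the network of a kind with home $W$. Then $|\omega(v)|\le2$, and $\omega$ is empty on pools and constant on classes. We obtain $G$ from $G'$ by deleting every edge whose ends can be named $v,w$ so that
\begin{equation}\label{eq:delete}
\tau(v)\cap\big(\tau(w)\cup\omega(w)\big)\ne\emptyset.
\end{equation}

A given pool occurs in at most a $t/q^4$ fraction of the addresses for any group. Since classes and cells have at least $\Phi$ vertices, it lies in $\tau(v)$ for at most a $2t/q^4\le q^{-3}$ fraction of the vertices $v$ of any class or cell. This proves the following.

\begin{observation}\label{obs:spread}
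For any set of at most $q$ pools and any class or cell $X$, there are at most $|X|/q^2$ vertices $v\in X$ for which $\tau(v)$ meets this set.
\end{observation}

We now verify the two properties required of $G$.

\begin{lemma}\label{lem:robust}
In every coloring of $V(G)$ with $q$ colors, some vertex has more than $r$ neighbors of its own color.
\end{lemma}
\begin{proof}
Suppose that $c$ is a coloring with no such vertex. For $x\in V(H)$, let $\varphi(x)$ be a most frequent color on its class, and let $\omega(x)$ be the value of $\omega$ on this class. We claim that
\begin{equation}\label{eq:majority}
\text{if $v$ is joined in $G'$ to the class of $x$ and $\tau(v)\cap\omega(x)=\emptyset$, then $c(v)\ne\varphi(x)$.}
\end{equation}
Indeed, $v$ keeps its edge to each $w$ in the class for which $\tau(w)$ avoids $\tau(v)\cup\omega(v)$. By Observation~\ref{obs:spread}, it has at least $(q^{-1}-q^{-2})2qr>r$ neighbors of color $\varphi(x)$.

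For an edge $xy$ of $H$, Observation~\ref{obs:spread} gives a vertex $v$ of color $\varphi(y)$ in the class of $y$ with $\tau(v)\cap\omega(x)=\emptyset$. Hence $\varphi$ is proper. By Lemma~\ref{lem:core}(i), after renaming the colors, some $P_\kappa$ is on. Observation~\ref{obs:route}(a) yields a group $Z$ of kind $\kappa$ whose output is on, and for each private color $j$ a private pin $x_j$ of $Z$ with index $j$ and $\varphi(x_j)=j$.

If $Z$ has shared colors, the output of some pattern is on as well. Let $W$ be the pool of this pattern that is matched with a shared color $j$. For each $i\ne j$, the register with role $(j,i)$ has a driver to which $\varphi$ gives color $i$. These $q-1$ drivers specify a row and a column of $W$, so they are all joined to one cell $A_j$. They also have a common value $\omega_j$ of $\omega$. By~\eqref{eq:majority}, every $w\in A_j$ with $\tau(w)\cap\omega_j=\emptyset$ has color $j$.

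Let $u\in Z$ be the vertex with address $(A_j)_j$ whose box contains the point $(x_j)_j$, and put $j:=c(u)$. Suppose that $j$ is private. The set $\omega(x_j)$ can only contain the home of $\kappa$, which is not in $\tau(u)$ by (A2). This contradicts~\eqref{eq:majority}. So $j$ is shared. Every $w\in A_j$ for which $\tau(w)$ avoids the at most $q$ pools in $\tau(u)\cup\omega(u)\cup\omega_j$ is a neighbor of $u$ of color $j$. There are at least $(1-q^{-2})(1+q^{-1})r>r$ such vertices, again a contradiction.
\end{proof}

\begin{lemma}\label{lem:critical}
For every $u\in V(G)$, the graph $G-u$ is $q$-colorable.
\end{lemma}
\begin{proof}
Let $Z$ be the group of $u$ and let $\kappa$ be its kind. Let $(A_j)_j$ be the address of $u$, and choose a point $(x_j)_j$ in its box.

We first color $H$. On $\Gamma$ use $\psi_\kappa$. In the network of $\kappa$, use Observation~\ref{obs:route}(b) to select the output of $Z$, the pins $x_j$, the output of the pattern of $u$, and the drivers of this pattern that are joined to the cells $A_j$. Give all remaining vertices their default colors. The resulting coloring $\varphi$ is proper.

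The default color of a vertex of $G$ is the side of its group. Call a class \emph{exceptional} if its color under $\varphi$ is not the default. The selectors just used have distinct roles, and for each pool we selected at most one driver of each index. Hence \emph{every group contains at most one exceptional class}. By Lemma~\ref{lem:core}(iii), the kind of a group with an exceptional class lies in
$$\mathcal A:=\{\kappa^+\}\cup\{Y_i:i\ne\iota(\kappa)\}\cup\{D_W:W\in\tau(u)\}.$$
By the choice of $\iota$ and by (A2), the chains of the source kinds in $\mathcal A$ do not contain $\kappa$. So they contain none of the four distinct kinds $\kappa,\kappa^+,\kappa^{++},\kappa^{+++}$. Writing $\mathcal A^+$ for the set of successors of $\mathcal A$, we conclude that
\begin{equation}\label{eq:disjoint}
\{\kappa\},\ \mathcal A,\ \mathcal A^+,\ \mathcal A^{++}\text{ are pairwise disjoint.}
\end{equation}
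We color $G$ in four steps. A \emph{conflict} is a monochromatic edge of $G-Z$.

\smallskip
\emph{Step 1.} Color the classes according to $\varphi$, and give all other vertices outside the pools their default colors. Color each pool with its base color $b$, except that each $A_j$ gets color $j$ and the other cells in its row get color $b'$.

Edges of types (E1) and (E2) cause no conflict, since $\varphi$ is proper, drivers that were not selected have color $1$, and the pools were colored to avoid the selected drivers. A vertex with available blocks has color $0$, $1$, $2$, its index, or a color in the block of its own pool. By (A1) and (A2) this color is in no available block, so (E3) causes no conflict either. The private pins of all groups other than $Z$ have default colors. Thus every conflict runs from an exceptional class of color $1-\eps$, in a group $Z'$ of side $\eps$, to the class of a private pin of $Z'$.

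\smallskip
\emph{Step 2.} For every group $Z'$ with such a class, recolor the classes of all private pins of $Z'$ with $2$.

The recolored classes have kinds in $\mathcal A^+$. We check that none of their neighbors has color $2$. Their neighbors along (E1) lie in the copies leading to them, which have default colors. The group $Z'$ has only one exceptional class and is not recolored, by~\eqref{eq:disjoint}, so it uses only the colors $0$ and $1$. The pins in the boxes of recolored vertices have kinds in $\mathcal A^{++}$, so they have default colors by~\eqref{eq:disjoint}. Finally, cells have colors at least $4$. Hence no conflicts remain.

\smallskip
\emph{Step 3.} This step applies only if $\kappa$ has a home $W$. Recolor with $3$ every vertex $v$ with $W\in\tau(v)$. If $Z\ne W$, recolor $W$ with $0$. If $Z=W$, also recolor with $3$ the classes of all drivers of $W$ and of all private pins of $W$ other than the $x_j$.

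Consider first a vertex $v$ with $W\in\tau(v)$. Every vertex $w$ of color $3$ outside the classes of $\Gamma$ satisfies $W\in\tau(w)\cup\omega(w)$, so it is not adjacent to $v$, by~\eqref{eq:delete}. A class of $\Gamma$ with color $3$ has neighbors only in the kinds $Y_i$, $Y_i^+$ and $\kappa^+$, by Lemma~\ref{lem:core}(ii). The block of $W$ is available for no group of these kinds. So $v$ is in no conflict.

If $Z\ne W$, then the drivers and private pins of $W$ have color $1$, and all other neighbors of $W$ have colors at least $3$. If $Z=W$, then the neighbors outside $Z$ of a recolored pin lie in the copy leading to it, in private pins of a group other than $W$, or in cells. Such a neighbor $v$ has color $3$ only if $W\in\tau(v)$. In both cases there are still no conflicts.

\smallskip
\emph{Step 4.} It remains to recolor the independent set $Z\setminus\{u\}$. We claim that every neighbor in $G$ of a vertex $v\in Z$ either has the anchor color of $Z$, or has its color from Step~1 and lies in a cell of the address of $v$ or in the class of a pin $x_j$ that occurs in the box of $v$.

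If $Z$ is a pool, this is immediate from Step~3. Otherwise let $\eps$ be the side of $Z$. The vertices recolored with $3$ in Step~3 are not adjacent to $v$, because the home of $\kappa$ lies in $\omega(v)$. By~\eqref{eq:disjoint}, the private pins of $Z$ were not recolored in Step~2, so those other than the $x_j$ have color $1-\eps$. By (A2), the cells of the address of $v$ were not recolored with $0$. Three sorts of neighbors remain.
\begin{itemize}
\item \emph{Neighbors along \textup{(E1)}.} No class in $Z$ comes from $P_\kappa$ or from the network of $\kappa$. By Lemma~\ref{lem:core}(ii) and (iii), these neighbors received color $1-\eps$ in Step~1. They kept it in Step~2, since a private pin has the same kind as its neighbors in $H$, and $\kappa\notin\mathcal A^+$.
\item \emph{Vertices of a pool $W$ that has a driver or private pin in $Z$.} Then $\eps=1$ and $W$ is the home of $\kappa$, so they have color $0=1-\eps$.
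\item \emph{Vertices of another group that has a private pin in $Z$.} That group has side $1-\eps$ and a kind $\lambda$ with $\lambda^+=\kappa$. By~\eqref{eq:disjoint} we have $\lambda\notin\mathcal A\cup\mathcal A^+$, so they have their default color $1-\eps$.
\end{itemize}
This proves the claim.

Now let $v\in Z\setminus\{u\}$. If $v$ and $u$ have different addresses, then some $A_j$ is not in the address of $v$. In Step~1 no other cell received the signal color $j$, so we can color $v$ with $j$. If they have the same address, then the box of $v$ does not contain the point $(x_j)_j$, so some pin $x_j$ does not occur in it. This $j$ is not the anchor, whose register has only one pin. In Step~1 the cells of the address of $v$ received shared colors, so again we can color $v$ with $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that~\eqref{eq:condition} holds for all large $n$. Lemma~\ref{lem:critical} gives $\chi(G-u)\le k-1$ for every $u$, and hence $\chi(G)\le k$. Lemma~\ref{lem:robust} gives $\chi(G-R)\ge k$ whenever $\Delta(R)\le r$. So $G$ is as required, and it remains to choose $c_k$.

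For $q<25$, take $t=0$ and $c_k=q^{-30}$. Then $m\ge q^{30}n^{1/(q-1)}$, which is~\eqref{eq:condition}.

For $q\ge25$, take $t=\lfloor\sqrt q\rfloor-2$, so that $p\le8\sqrt q$. For large $n$ we have $tq^4\ell_0^2\ge(1-3/q)m$. Using $t!\le et(t/e)^t$ and $t^2\le q$, we get
$$\binom{q^4}t\ell_0^{2t}\ge\frac{\big((1-1/q)q^4\ell_0^2\big)^t}{t!}\ge\frac1{et}\left(\Big(1-\frac4q\Big)\frac{em}q\right)^t.$$
Since $t(t-2)+p=q-1$, it follows that
$$\Phi\cdot\left(\frac m{q^{30}}\right)^p\ge\left(\beta\,\frac{em}q\right)^{q-1},\qquad\text{where }\ \beta^{q-1}:=\frac{(1-4/q)^q}{(et)^t(eq^{29})^p}.$$
Thus~\eqref{eq:condition} holds with $c_k:=\beta e/q$. As $q\to\infty$ we have $\beta=1-O(\log q/\sqrt q)$, which completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}

Like Skottova and Steiner~\cite{ss}, we look for a vertex $u$ with few neighbors in one color class of a coloring of $G-u$. We combine random sampling with the following lemma. It is a slightly weaker form of Lov\'asz's bound on the size of hypergraph forests~\cite{lovasz}, and we include a short proof.

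\begin{lemma}[cf.~\cite{lovasz}]\label{lem:forest}
Let $T_1,\dots,T_N$ be $q$-subsets of a set $X$. Suppose that for each $i$ there is a coloring of $X$ under which $T_j$ is rainbow if and only if $j=i$. Then $N\le\binom{|X|}{q-1}$.
\end{lemma}
\begin{proof}
Work with vectors over $\mathbb F_2$ indexed by the $(q-1)$-subsets of $X$. Let $\mathbf a_j$ indicate the subsets of $T_j$, and let $\mathbf b_i$ indicate the subsets whose set of colors in the $i$-th coloring is $\{1,\dots,q-1\}$. A rainbow $q$-set contains one subset of the latter sort, and any other $q$-set contains zero or two. So $\langle\mathbf a_j,\mathbf b_i\rangle=1$ exactly when $i=j$, and the $\mathbf a_j$ are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $d$ be the least size of a critical star in the given graph $G$. We must show that $d^{q-1}\le3qn^{q-2}/(q-1)!$. This is clear for $d=1$, as $n>q$, so assume $d\ge2$.

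For every vertex $u$, fix a proper $q$-coloring $\varphi_u$ of $G-u$. The edges from $u$ to any one color class form a critical star, so $u$ has at least $d$ neighbors of each color.

Form a set $X$ by including each vertex independently with probability $\theta:=2/(qd)\le1/3$. Let $U$ be the set of vertices $u\notin X$ for which some $T_u\subseteq X\cap N(u)$ is rainbow under $\varphi_u$. For distinct $u,v\in U$, the set $T_v$ misses the color $\varphi_u(v)$ under $\varphi_u$. Hence $|U|\le\binom{|X|}{q-1}$ by Lemma~\ref{lem:forest}.

Using $1-e^{-x}\ge xe^{-x/2}$ for $x\ge0$, every vertex $u$ satisfies
$$\mathbb P(u\in U)\ge(1-\theta)\big(1-e^{-2/q}\big)^q\ge\frac2{3e}\left(\frac2q\right)^q.$$
Taking expectations gives
$$\frac{2n}{3e}\left(\frac2q\right)^q\le\binom n{q-1}\theta^{q-1}\le\frac1{(q-1)!}\left(\frac{2n}{qd}\right)^{q-1}.$$
Therefore $d^{q-1}\le\frac{3e}4\,qn^{q-2}/(q-1)!$, which suffices. The estimate for $C_k$ follows from Stirling's formula.
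\end{proof}

\end{document}
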